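\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Two weight estimate for the Hilbert transform\\ and the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The problem treated here is to estimate the norm of the Hilbert transform between two weighted $L^2$ spaces by testing it on intervals. Nazarov, Treil and Volberg \cite{NTV} proved such an estimate under a Poisson $A_2$ condition, provided that two maximal operators pass the same test. We give a short proof of their theorem. It consists of an elementary passage from intervals to Cauchy kernels, the computation of two Laplacians, and the maximum principle.

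The proof in \cite{NTV} rests on random dyadic lattices, good and bad intervals, a corona decomposition, and three paraproducts. The maximal operators enter through the \emph{pivotal condition}, which Lacey, Sawyer and Uriarte-Tuero \cite{LSU} showed not to be necessary. Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L} removed it, and Hyt\"onen \cite{Hy} went on to allow common atoms. These works keep the dyadic scheme and add energy estimates, a two weight inequality for the Poisson integral, and a recursive stopping construction. A recent account of the subject is in the introduction of \cite{LSSW}.

None of these tools appears below. Our estimate of the Hilbert transform does not use the maximal operators either, so it also reproves the theorem of \cite{LSSU}, \cite{L}. It is, however, tied to the Hilbert kernel, and it does not reach the extension in \cite{Hy}.

Let us explain where the difficulty lies and how it is avoided. For Haar multipliers and other well localized operators, Nazarov, Treil and Volberg \cite{NTVwl} found a simple argument: the operator is the sum of two paraproducts and a nearly diagonal part, and the Carleson imbedding theorem bounds the paraproducts. The Hilbert transform is not well localized with respect to a dyadic lattice, and its tails cause most of the work in the papers above. We replace the average of $f$ over a dyadic interval by the ratio of the Poisson integrals of $f\,d\mu$ and $d\mu$. With these averages the splitting into two paraproducts and a diagonal term is \emph{exact}. This is Lemma \ref{identity}, which we have not seen elsewhere. It is suggested by the classical description of the Hilbert transform as a martingale transform along Brownian motion, and by Doob's $h$-transform, but no probability is needed.

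The other ingredients have a history. Harmonic extensions were used for weighted estimates of the Hilbert transform in \cite{NTtr}, \cite{TVZ}, and together with Bellman functions in \cite{NTVb}, \cite{NV}, \cite{PW}. The function in Section \ref{bellman} is adapted from the Bellman function of the Carleson imbedding theorem \cite{NThunt}. The commutation relation of Section \ref{necessity} is familiar from rank one perturbations, see \cite{LT}.

\section{Two weight Hilbert transform. Definitions and statements}
\label{prelim}

For one weight, boundedness of the Hilbert transform was characterized in complex variable terms by Helson and Szeg\H{o} \cite{HS}, and by the $A_2$ condition by Hunt, Muckenhoupt and Wheeden \cite{HMW}. Cotlar and Sadosky \cite{CS} extended the first result to two weights. The second does not extend, even with Poisson averages, by an example of Nazarov (see \cite{NV}). One adds test conditions of the kind introduced by Sawyer \cite{S} for the maximal operator.

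Let $\mu,\nu$ be positive Radon measures on $\R$. Functions are complex valued, $\|\cdot\|_\mu$ is the norm of $L^2(\mu)$, and $(f,g)_\mu:=\int fg\,d\mu$ is the \emph{bilinear} pairing. The letter $A$ denotes absolute constants, and $I$ denotes a bounded interval. We omit the usual factors $1/\pi$.

As in \cite{NTV}, a \emph{Hilbert transform} $H_\mu$ is any bounded linear operator from $L^2(\mu)$ to $L^2(\nu)$ such that, for compactly supported $f$,
\begin{equation}\label{def}
H_\mu f(s)=\int\frac{f(t)}{s-t}\,d\mu(t)\qquad\text{for $\nu$-a.e. } s\notin\supp f\,.
\end{equation}
The task is to bound the norm of every such operator. (Truncated operators are discussed at the end of the paper.) Define $H_\nu$ by
$$(H_\mu f,g)_\nu=-(f,H_\nu g)_\mu\,.$$
By Fubini's theorem it is a Hilbert transform from $L^2(\nu)$ to $L^2(\mu)$. Using the Hermitian adjoint instead would only conjugate $H_\nu\chi_I$. For $z=x+iy\in\C_+$ and a measure $\sigma$ put
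$$
P_\sigma(z):=\int\frac{y}{|t-z|^2}\,d\sigma(t)\,,\qquad\text{and let}\qquad
M_\mu f(s):=\sup_{I\ni s}\frac1{|I|}\int_I|f|\,d\mu\,.
$$

Here is the main theorem of \cite{NTV}. We write the test conditions in the form in which they are used in the proof there.

\begin{thm}\label{main}
Suppose that
\begin{equation}\label{poisson}
P_\mu(z)P_\nu(z)\le C_p\qquad\forall z\in\C_+\,,
\end{equation}
and that for all intervals $I$
\begin{align}
\|H_\mu\chi_I\|_\nu^2&\le C_\chi\,\mu(I)\,,&\|H_\nu\chi_I\|_\mu^2&\le C_\chi\,\nu(I)\,,\label{testH}\\
\|M_\mu\chi_I\|_\nu^2&\le C_M\,\mu(I)\,,&\|M_\nu\chi_I\|_\mu^2&\le C_M\,\nu(I)\,.\label{testM}
\end{align}
Then the norms of $H_\mu,M_\mu:L^2(\mu)\to L^2(\nu)$ and of $M_\nu:L^2(\nu)\to L^2(\mu)$ are bounded in terms of $C_p,C_\chi,C_M$ alone.
\end{thm}

The assertion about $M_\mu,M_\nu$ is Sawyer's theorem; we recall its proof in Section \ref{end}. The assertion about $H_\mu$ is contained in the next statement, due to \cite{LSSU}, \cite{L}. This is the statement we prove.

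\begin{thm}\label{strong}
Suppose that \eqref{poisson} holds and that for all intervals $I$
\begin{equation}\label{local}
\int_I|H_\mu\chi_I|^2\,d\nu\le C_\chi\,\mu(I)\,,\qquad
\int_I|H_\nu\chi_I|^2\,d\mu\le C_\chi\,\nu(I)\,.
\end{equation}
Then $\|H_\mu\|\le A\,(C_p+C_\chi)^{1/2}$.
\end{thm}

\section{A commutation relation. Necessity of the conditions}
\label{necessity}

Restrict both measures to $J=[-n,n]$ and replace $H_\mu$ by $\chi_JH_\mu\chi_J$. This preserves \eqref{def}, \eqref{poisson} and \eqref{local}, and $\|\chi_JH_\mu\chi_J\|\to\|H_\mu\|$ as $n\to\infty$. Also, \eqref{poisson} rules out common atoms, since $P_\mu(z)P_\nu(z)\ge\mu(\{x\})\nu(\{x\})/y^2$. So in Sections \ref{necessity}--\ref{bellman} we assume that \emph{$\mu$ and $\nu$ are nonzero, have compact supports, and have no common atoms.} In particular, $H_\mu1$ and $H_\nu1$ are defined.

We use the Cauchy kernels and Cauchy integrals
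$$
k_z(t):=\frac{\sqrt y}{t-z}\,,\qquad
\CC^+_\sigma(z):=\int\frac{d\sigma(t)}{t-z}\,,\qquad
\CC^-_\sigma(z):=\int\frac{d\sigma(t)}{t-\bar z}\,,\qquad z\in\C_+\,.
$$
Then $|k_z|^2$ is the Poisson kernel. For every finite complex measure $\sigma$, the function $\CC_\sigma^+$ is holomorphic, $\CC_\sigma^-$ is antiholomorphic, and
\begin{equation}\label{jump}
\CC^+_\sigma-\CC^-_\sigma=2iP_\sigma\,.
\end{equation}

\begin{lm}\label{comm}
For $f\in L^2(\mu)$ and $z\in\C_+$,
$$
H_\mu(k_zf)=k_z\,\bigl(H_\mu f+\CC^+_{f\mu}(z)\bigr)\,,\qquad
H_\mu(\bar k_zf)=\bar k_z\,\bigl(H_\mu f+\CC^-_{f\mu}(z)\bigr)\,.
$$
The same holds with $\mu$ and $\nu$ exchanged.
\end{lm}

\begin{proof}
Let $X$ be multiplication by the independent variable, and consider the bounded operator
$$Lf:=XH_\mu f-H_\mu Xf-\int f\,d\mu$$
from $L^2(\mu)$ to $L^2(\nu)$. It does not change if a constant is subtracted from $X$. By \eqref{def}, $Lf=0$ outside $\supp f$.

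Partition $\R$ into half-open intervals $I$ of length $\e$. Exhausting $I$ by compact intervals, we see that $L(\chi_If)=0$ outside $I$. Thus $L$ is the orthogonal sum of the operators $\chi_IL\chi_I$. Subtracting the center of $I$ from $X$ in each of them, we get
$$\|L\|\le\e\|H_\mu\|+\max_I\bigl(\mu(I)\nu(I)\bigr)^{1/2}.$$
Here $\mu(I)\nu(I)\le(\mu\times\nu)\{|s-t|\le\e\}$, which tends to $0$ with $\e$ because there are no common atoms. Hence $L=0$. Apply this to $k_zf$ with $X-z$ in place of $X$, and to $\bar k_zf$ with $X-\bar z$.
\end{proof}

The necessity of \eqref{testH} and \eqref{testM} is clear. For measures without common atoms \eqref{poisson} is necessary too. Indeed, Lemma \ref{comm} and \eqref{jump} give
$$(H_\mu k_z,\bar k_z)_\nu-(H_\mu\bar k_z,k_z)_\nu=2iP_\mu(z)P_\nu(z)\,,$$
and the left side has modulus at most $2\|H_\mu\|(P_\mu(z)P_\nu(z))^{1/2}$. So $P_\mu P_\nu\le\|H_\mu\|^2$, and monotone convergence removes the restriction on the supports. This is a version of the Blaschke factor argument in \cite[Section 3]{NTV}.

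\section{The start of the proof. From intervals to Cauchy kernels}
\label{start}

The first step is to change the test functions.

\begin{lm}\label{kernels}
Assume \eqref{poisson} and \eqref{local}. Then, with $K=A\,(C_p+C_\chi)^{1/2}$, for all $z\in\C_+$
\begin{equation}\label{testK}
P_\mu(z)P_\nu(z)\le K^2,\qquad
\|H_\mu k_z\|_\nu\le K\|k_z\|_\mu\,,\qquad
\|H_\nu\bar k_z\|_\mu\le K\|k_z\|_\nu\,.
\end{equation}
\end{lm}

\begin{proof}
The first inequality is \eqref{poisson}. We prove the second; for the third, exchange the measures and replace $i$ by $-i$ in the Cauchy kernel. Changing the variable to $(t-x)/y$ and dividing both measures by $y$ preserves all constants. So let $z=i$. By Lemma \ref{comm} we have to estimate
$$\|H_\mu k_i\|_\nu^2=\int\frac{|H_\mu1(s)+\CC^+_\mu(i)|^2}{1+s^2}\,d\nu(s)\,.$$

Let $I_j:=[-2^j,2^j]$ for $j\ge0$, let $E_0:=I_0$, and let $E_j:=I_j\setminus I_{j-1}$ for $j\ge1$. Put $m_j:=\mu(E_j)$ and $n_j:=\nu(E_j)$. On $E_j$ the quantity $|t-i|$ is comparable to $2^j$, so
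$$m:=\sum_j4^{-j}m_j\le A\,\|k_i\|_\mu^2\,.$$
Condition \eqref{poisson} at the point $2^li$ gives
\begin{equation}\label{tails}
\mu(I_l)\sum_{j\ge l}4^{-j}n_j\le4C_p\,,\qquad
\nu(I_l)\sum_{j\ge l}4^{-j}m_j\le4C_p\,.
\end{equation}
By \eqref{def}, for $\nu$-a.e. $s\in E_j$,
$$
H_\mu1(s)+\CC^+_\mu(i)=H_\mu\chi_{I_{j+1}}(s)+\int_{I_{j+1}}\frac{d\mu(t)}{t-i}
+\int_{\R\setminus I_{j+1}}\frac{(s-i)\,d\mu(t)}{(s-t)(t-i)}\,.
$$
In the last integral $|s-t|\ge|t|/2$. Therefore
$$
|H_\mu1(s)+\CC^+_\mu(i)|\le|H_\mu\chi_{I_{j+1}}(s)|+A\sum_{k\le j}2^{-k}m_k+A\,2^j\sum_{k>j}4^{-k}m_k\,.
$$
Square, integrate over $E_j$ against $4^{-j}d\nu$, and sum in $j$. Three sums appear. By \eqref{local} the first is
$$
\sum_j4^{-j}\int_{E_j}|H_\mu\chi_{I_{j+1}}|^2\,d\nu\le C_\chi\sum_j4^{-j}\sum_{k\le j+1}m_k\le A\,C_\chi\,m\,.
$$
The other two are instances of the weighted Hardy inequality \cite{M}, but it is enough to expand the squares and use \eqref{tails}:
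\begin{align*}
\sum_j4^{-j}n_j\Bigl(\sum_{k\le j}2^{-k}m_k\Bigr)^2
&\le2\sum_k2^{-k}m_k\sum_{l\ge k}2^{-l}\Bigl(m_l\sum_{j\ge l}4^{-j}n_j\Bigr)\le16\,C_p\,m\,,\\
\sum_jn_j\Bigl(\sum_{k>j}4^{-k}m_k\Bigr)^2
&\le2\sum_k4^{-k}m_k\Bigl(\nu(I_k)\sum_{l\ge k}4^{-l}m_l\Bigr)\le8\,C_p\,m\,.\qedhere
\end{align*}
\end{proof}

Theorem \ref{strong} is now reduced to the following statement, in which intervals play no role.

\begin{thm}\label{rkt}
If \eqref{testK} holds for all $z\in\C_+$, then $\|H_\mu\|\le10K$.
\end{thm}

The next two sections prove it. Dividing $\mu$, $\nu$ and $H_\mu$ by $K$, we may assume that $K=1$.

\section{The diagonal term and two paraproducts}
\label{para}

Fix $f,g\in C_c^\infty(\R)$. Introduce the harmonic functions on $\C_+$
$$U:=P_\mu\,,\qquad V:=P_\nu\,,\qquad F:=P_{f\mu}\,,\qquad G:=P_{g\nu}\,,$$
and the Poisson averages of $f$, $g$, $H_\nu1$, $H_\mu1$:
$$
u:=\frac FU\,,\qquad v:=\frac GV\,,\qquad
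a:=\frac{P_{(H_\nu1)\mu}}U\,,\qquad b:=\frac{P_{(H_\mu1)\nu}}V\,.
$$
They are smooth because $U,V>0$. We localize the bilinear form at the point $z$ and subtract the contribution of the averages:
$$
B(z):=(H_\mu(k_zf),\bar k_zg)_\nu\,,\qquad
W(z):=(H_\mu k_z,\bar k_z)_\nu\,,\qquad R:=B-uvW\,.
$$
Since also $W(z)=-(k_z,H_\nu\bar k_z)_\mu$, Lemma \ref{comm} gives
\begin{equation}\label{BW}
B=P_{(gH_\mu f)\nu}+\CC^+_{f\mu}\,G\,,\qquad
\frac WV=b+\CC^+_\mu\,,\qquad\frac WU=-a-\CC^-_\nu\,.
\end{equation}

For complex functions on $\C_+$ write $|\nabla\f|^2:=|\f_x|^2+|\f_y|^2$ and
$$
\nabla\f\cdot\nabla\psi:=\f_x\psi_x+\f_y\psi_y=2(\partial\f\,\bar\partial\psi+\bar\partial\f\,\partial\psi)\,,\qquad
[\f,\psi]:=4i\,\partial\f\,\bar\partial\psi\,,
$$
where $\partial=\frac12(\partial_x-i\partial_y)$ and $\bar\partial=\frac12(\partial_x+i\partial_y)$. Note that $|[\f,\psi]|\le2|\nabla\f||\nabla\psi|$.

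\begin{lm}\label{identity}
The Laplacian of $R$ is given by
\begin{equation}\label{key}
\tfrac12\Delta R=\bigl(UV[u,v]-W\,\nabla u\cdot\nabla v\bigr)-uV\,\nabla b\cdot\nabla v+vU\,\nabla u\cdot\nabla a\,.
\end{equation}
\end{lm}

\begin{proof}
By \eqref{jump}, $\partial\CC^+_\sigma=2i\,\partial P_\sigma$ and $\bar\partial\CC^-_\sigma=-2i\,\bar\partial P_\sigma$. Hence
\begin{equation}\label{CR}
\nabla\CC^+_\sigma\cdot\nabla\psi=[P_\sigma,\psi]\,,\qquad
\nabla\f\cdot\nabla\CC^-_\sigma=-[\f,P_\sigma]\,.
\end{equation}
The three functions on the right of the first formula in \eqref{BW} are harmonic, so $\frac12\Delta B=\nabla\CC^+_{f\mu}\cdot\nabla G=[F,G]$. In the same way $\frac12\Delta W=[U,V]$. As $F=uU$ and $G=vV$, we obtain
\begin{equation}\label{DB}
\tfrac12\Delta B=UV[u,v]+uv[U,V]+uV[U,v]+vU[u,V]\,.
\end{equation}

Since $U$ and $uU$ are harmonic, $\frac12\Delta u=-\nabla u\cdot\nabla U/U$. Likewise $\frac12\Delta v=-\nabla v\cdot\nabla V/V$. So the product rule gives
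$$
\tfrac12\Delta(uvW)=W\,\nabla u\cdot\nabla v+uv[U,V]
+uV\,\nabla\Bigl(\frac WV\Bigr)\cdot\nabla v+vU\,\nabla u\cdot\nabla\Bigl(\frac WU\Bigr)\,.
$$
By \eqref{BW} and \eqref{CR},
$$
\nabla\Bigl(\frac WV\Bigr)\cdot\nabla v=\nabla b\cdot\nabla v+[U,v]\,,\qquad
\nabla u\cdot\nabla\Bigl(\frac WU\Bigr)=-\nabla u\cdot\nabla a+[u,V]\,.
$$
When we subtract $\frac12\Delta(uvW)$ from \eqref{DB}, the last three terms of \eqref{DB} cancel, and \eqref{key} remains.
\end{proof}

The expression in parentheses in \eqref{key} is the diagonal term. The other two terms are the paraproducts with symbols $H_\mu1$ and $H_\nu1$. By \eqref{testK} with $K=1$,
\begin{equation}\label{size}
UV\le\sqrt{UV}\,,\qquad|W|\le\|H_\mu k_z\|_\nu\|k_z\|_\nu\le\sqrt{UV}\,.
\end{equation}
So the diagonal term has modulus at most $3\sqrt{UV}\,|\nabla u||\nabla v|$. Applying $2pq\le p^2+q^2$ to each of the three terms, we separate $f$ from $g$:
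\begin{equation}\label{DR}
|\Delta R|\le\bigl(4U|\nabla u|^2+|u|^2V|\nabla b|^2\bigr)+\bigl(4V|\nabla v|^2+|v|^2U|\nabla a|^2\bigr)\,.
\end{equation}

\section{The Bellman function. The maximum principle}
\label{bellman}

In $L^2(\mu)$, the orthogonal projection of $k_zf$ onto the multiples of $k_z$ is $u(z)k_z$. Therefore
\begin{equation}\label{var}
\|k_zf\|_\mu^2-|u(z)|^2U(z)=\|k_z(f-u(z))\|_\mu^2=\min_{c\in\C}\|k_z(f-c)\|_\mu^2\,.
\end{equation}
The same holds for the other three Poisson averages.

\subsection{The estimate of the Laplacian}

If $h$ is harmonic and $S$ is smooth and positive, then
\begin{equation}\label{quot}
\Delta\frac{|h|^2}S=2S\,|\nabla w|^2-|w|^2\Delta S\,,\qquad w:=\frac hS\,.
\end{equation}
For real $h$ this follows by taking the divergence of $\nabla(h^2/S)=2w\nabla h-w^2\nabla S$ and using $\nabla h-w\nabla S=S\nabla w$. For complex $h$, add the formulas for the real and imaginary parts.

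Consider the variance of $H_\mu1$,
$$D:=P_{|H_\mu1|^2\nu}-|b|^2V\,.$$
By \eqref{var} for $H_\mu1\in L^2(\nu)$, Lemma \ref{comm}, and \eqref{testK},
$$
0\le D(z)\le\|k_z(H_\mu1+\CC^+_\mu(z))\|_\nu^2=\|H_\mu k_z\|_\nu^2\le U(z)\,.
$$
This inequality serves as the Carleson condition. By \eqref{quot} with $h=bV$ and $S=V$, we have $\Delta D=-2V|\nabla b|^2$. Now put
$$\Phi:=\frac{|F|^2}U+\frac{|F|^2}{U+D}\,.$$
Apply \eqref{quot} with $h=F$, first for $S=U$ and then for $S=U+D\le2U$. We get
$$
\Delta\Phi\ge2U|\nabla u|^2+\frac{|F|^2}{(U+D)^2}\cdot2V|\nabla b|^2
\ge2U|\nabla u|^2+\tfrac12|u|^2V|\nabla b|^2\,.
$$
Let $\Phi_*$ be built in the same way from $g$, with $\mu$ and $\nu$ exchanged and $\bar k_z$ in place of $k_z$. Then $\Delta\Phi_*\ge2V|\nabla v|^2+\frac12|v|^2U|\nabla a|^2$, and \eqref{DR} gives
\begin{equation}\label{dom}
|\Delta R|\le2\,\Delta(\Phi+\Phi_*)\,.
\end{equation}

The function
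$$N(z):=\|k_zf\|_\mu^2+\|k_zg\|_\nu^2=P_{|f|^2\mu}(z)+P_{|g|^2\nu}(z)$$
is harmonic. Since $|u|^2U\le\Phi\le2|u|^2U$, and likewise for $\Phi_*$, \eqref{var} shows that
\begin{equation}\label{range}
|u|^2U+|v|^2V\le\Phi+\Phi_*\le2N\,.
\end{equation}

\subsection{The behavior at the boundary}

By \eqref{dom} the function
$$\Psi:=\re R+2(\Phi+\Phi_*)-5N$$
is subharmonic in $\C_+$, and $\Psi\le|R|-N$ by \eqref{range}. Fix $z$ and regard $u=u(z)$, $v=v(z)$ as constants. Then
$$R(z)=(H_\mu(k_z(f-u)),\bar k_zg)_\nu+(H_\mu(uk_z),\bar k_z(g-v))_\nu\,.$$
We have $\|uk_z\|_\mu\le\|k_zf\|_\mu$ by \eqref{var}. So the Cauchy inequality and $pq\le\frac14p^2+q^2$ give
\begin{equation}\label{bdry}
\Psi(z)\le|R(z)|-N(z)\le\tfrac14\|H_\mu\|^2\bigl(\|k_z(f-u)\|_\mu^2+\|k_z(g-v)\|_\nu^2\bigr)\,.
\end{equation}
Only the finiteness of $\|H_\mu\|$ will matter here. Taking $c=f(x)$ in \eqref{var}, we find
$$
\|k_z(f-u)\|_\mu^2\le\int\frac{y\,|f(t)-f(x)|^2}{(t-x)^2+y^2}\,d\mu(t)\le y\,\|f'\|_\infty^2\,\mu(\R)\,,
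$$
and similarly for $g$. So the right side of \eqref{bdry} tends to $0$ as $y\to0$, uniformly in $x$. Taking $c=0$, we see that it is also at most $\frac14\|H_\mu\|^2N(z)$. This tends to $0$ as $|z|\to\infty$, because the measures have compact supports. By the maximum principle,
$$\Psi\le0\quad\text{in }\C_+\,.$$

By \eqref{size} and \eqref{range}, $|uvW|\le\frac12(|u|^2U+|v|^2V)\le2(\Phi+\Phi_*)$. Hence
$$\re B\le\re R+2(\Phi+\Phi_*)\le5N\,.$$
Given $\f,\psi\in C_c^\infty(\R)$, use this at $z=i$ with $f(t)=(t-i)\f(t)$ and $g(t)=(t+i)\psi(t)$. Then $k_if=\f$ and $\bar k_ig=\psi$, so
$$\re\,(H_\mu\f,\psi)_\nu\le5\bigl(\|\f\|_\mu^2+\|\psi\|_\nu^2\bigr)\,.$$
By density this holds for all unit vectors $\f\in L^2(\mu)$, $\psi\in L^2(\nu)$. Thus $\|H_\mu\|\le10$. This proves Theorem \ref{rkt}, and with it Theorem \ref{strong}.

\section{The maximal operators. The end of the proof}
\label{end}

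We return to general Radon measures. Since \eqref{testH} implies \eqref{local}, Theorem \ref{strong} bounds $H_\mu$. What is left of Theorem \ref{main} is Sawyer's estimate \cite{S}: condition \eqref{testM} implies $\|M_\mu\|,\|M_\nu\|\le A\,C_M^{1/2}$. It is quoted in \cite{NTV}. For completeness, here is the standard argument.

By the one-third trick, there are three dyadic lattices such that each interval lies in a member of one of them that is at most $A$ times longer. By monotone convergence it is then enough to estimate
$$\max_{I\in\mathcal F}\frac{\chi_I}{|I|}\int_I|f|\,d\mu\,,$$
where $\mathcal F$ is a finite family of intervals of positive $\mu$ measure from one lattice. Split the union of $\mathcal F$ into disjoint Borel sets $E(I)\subset I$ such that on $E(I)$ the maximum is attained at $I$. The square of the $L^2(\nu)$ norm of the maximum is
$$
\sum_{I\in\mathcal F}\alpha_I\Bigl(\frac1{\mu(I)}\int_I|f|\,d\mu\Bigr)^2,\qquad
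\alpha_I:=\Bigl(\frac{\mu(I)}{|I|}\Bigr)^2\nu(E(I))\,.
$$
For each $J$ in the lattice, $\sum_{I\subset J}\alpha_I\le\|M_\mu\chi_J\|_\nu^2\le C_M\,\mu(J)$. Under this condition the dyadic Carleson imbedding theorem (see, for example, \cite{NTVwl}) bounds the sum by $4C_M\|f\|_\mu^2$. The case of $M_\nu$ is symmetric. This finishes the proof of Theorem \ref{main}.

\bigskip

\noindent{\bf Remark on truncations.} The following is not needed for Theorem \ref{main}. It shows that nothing is lost by the convention that $H_\mu$ is bounded a priori. Let $H^\e_\mu,H^\e_\nu$ have the kernel $\chi_{\{|s-t|>\e\}}/(s-t)$. \emph{If \eqref{poisson} holds and these operators satisfy \eqref{local}, then $\|H^\e_\mu\|\le A(C_p+C_\chi)^{1/2}$.}

We may take $\e=1$ and compact supports. Let $\mu',\nu'$ be the images of $\mu,\nu$ under $t\mapsto t'=\lfloor t\rfloor$ and $s\mapsto s'=\lfloor s\rfloor+\frac12$. The Hilbert transform $H_{\mu'}:L^2(\mu')\to L^2(\nu')$ is a finite matrix. It has the same norm as the operator $T:L^2(\mu)\to L^2(\nu)$ with kernel $1/(s'-t')$.

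The kernel of $T-H^1_\mu$ has modulus at most $A/(1+(s-t)^2)$. Hence
$$|(T-H^1_\mu)f(s)|^2\le A\,P_{|f|^2\mu}(s+i)\,P_\mu(s+i)\,.$$
By \eqref{poisson}, the measure $P_\mu(s+i)\,d\nu(s)$ gives mass at most $2C_p$ to each unit interval. Integrating, we get $\|T-H^1_\mu\|^2\le AC_p$. So it suffices to check the hypotheses of Theorem \ref{strong} for $\mu',\nu'$.

For $y\ge1$ we have $P_{\mu'}\le AP_\mu$ and $P_{\nu'}\le AP_\nu$. For $y<1$, both measures $\sigma=\mu',\nu'$ satisfy $P_\sigma(z)\le y^{-1}P_\sigma(x+i)$. One of them has no mass within distance $\frac14$ of $x$, and for it $P_\sigma(z)\le AyP_\sigma(x+i)$. Thus $P_{\mu'}P_{\nu'}\le AC_p$ in $\C_+$.

Finally, given $I$, let $J$ be the interval $\{t:t'\in I\}$. Then
$$\int_J|T\chi_J|^2\,d\nu\le A(C_p+C_\chi)\,\mu'(I)\,.$$
The left side includes the contribution to $\int_I|H_{\mu'}\chi_I|^2\,d\nu'$ of every atom of $\nu'$ in $I$, except possibly the leftmost one, $c$. By the Cauchy inequality that atom contributes at most
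$$\mu'(I)\,\nu'(\{c\})\int\frac{d\mu'(t)}{(c-t)^2}\le A\,\mu'(I)\,P_{\nu'}(c+i)P_{\mu'}(c+i)\le AC_p\,\mu'(I)\,.$$
This is the first half of \eqref{local} for $\mu',\nu'$. The second half is checked in the same way, with the rightmost atom of $\mu'$ in $I$ as the possible exception.

\end{document}
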